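\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\U}{\mathcal U}
\newcommand{\W}{\mathcal W}
\newcommand{\pten}{\mathbin{\widehat\otimes}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Ave}{Ave}
\title[Amenability without approximation or symmetry]
{Amenable algebras of compact operators\\ without approximation or symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gr{\o}nb{\ae}k, Johnson and Willis proved that the algebra $\K(X)$ of compact
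operators is amenable when $X$ has a symmetrized approximation property, called
property $(\A)$. We show that neither the approximation nor the symmetry is
necessary. A Banach space $E$ is complemented in a space $X$ with $\K(X)$ amenable
if and only if $\K(E)$ has a bounded approximate identity, and the best constants
agree. Hence there is a separable reflexive space without the approximation
property whose algebra of compact operators is $1$-amenable. The same method shows
that $\K(C_p)$ is $1$-amenable for $1<p<\infty$. We then construct, for each $q>2$,
a subspace of $\ell_2\oplus\ell_q$ with a finite dimensional decomposition which
fails property $(\A)$, although its algebra of approximable operators is
$1$-amenable.
\end{abstract}
\maketitle

\section{Introduction}

The problem of deciding when the algebras $\K(X)$ and $\F(X)$ of compact and of
approximable operators on a Banach space $X$ are amenable goes back to Johnson
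\cite{J1}, who treated $\ell_p$, $1<p<\infty$, and $C[0,1]$. Gr{\o}nb{\ae}k, Johnson
and Willis \cite{GJW} extracted a general principle from these examples. Their
property $(\A)$ asks that the identity of $X$ be approximated by finite rank
projections whose ranges carry uniformly bounded irreducible groups. Their main
theorem, \cite[Theorem 4.2]{GJW}, says that $\F(X)=\K(X)$ is then amenable.

They also asked how much of this hypothesis is needed. Does amenability of $\K(X)$
force $X$ to have the approximation property (Question 7.2)? Does amenability force
property $(\A)$, or something like it (Question 7.3)? Does it place any restriction
on the complemented subspaces of $X$, apart from the existence of approximate
identities (Questions 7.5 and 7.6)? Is $\F(C_p)$ amenable, where $C_p$ is the
$\ell_p$-sum of a dense sequence of finite dimensional spaces (Question 7.7)?

The closest later work is that of Blanco and Gr{\o}nb{\ae}k \cite{BG}. They
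characterized amenability of $\F(X)$ by means of tensors which they call generalized
diagonals, and showed that it fails for Tsirelson's space. They reduced the question
about $C_p$ to a finite dimensional problem, which they left open. They also expressed
the belief that property $(\A)$ is not necessary, while noting that no example was
known. Blanco \cite{B} proved that amenability and symmetric amenability coincide for
$\F(X)$, and that some spaces which had been expected to fail property $(\A)$ in fact
have it. We know of no earlier answer to any of the questions listed above.

In Section 2 we show that the hypothesis of \cite[Theorem 4.2]{GJW} can be reduced to
the obvious necessary condition, provided that the space may be enlarged. Precisely,
$E$ is $1$-complemented in a space $X$ with $\K(X)$ $\lambda$-amenable if and only if
$\K(E)$ has an approximate identity bounded by $\lambda$ (Theorem~\ref{main}). This
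answers Questions 7.5 and 7.6 affirmatively. Applied to a space of Willis \cite{W}, it
answers Question 7.2 negatively. We also give a sufficient condition for amenability of
$\F(X)$ which mentions no groups (Theorem~\ref{suff}), and which answers Question 7.7
affirmatively. A by-product is that every Banach algebra embeds isometrically in an
amenable one.

These results do not decide whether the converse of \cite[Theorem 4.2]{GJW} holds for
$\F(X)$. Sections 3 to 6 show that it does not, even for subspaces of $L_q$ with a
finite dimensional decomposition (Theorem~\ref{noA}). The example also fails the weaker
form of property $(\A)$ proposed in \cite[Remark 4.2.a]{GJW}. Section 7 lists what
remains open.

Several ideas are borrowed. The tensors of Section 2 are modelled on the generalized
diagonals of \cite{BG}. We make them small by spreading vectors thinly in $\ell_q$,
$q>2$, a device from the work of Enflo \cite{E} and Davie \cite{D} on the approximation
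problem. The norm in Section 4 has the shape of Rosenthal's \cite{Ro}. The use of random
vectors to obtain spaces with few operators is due to Gluskin \cite{G}, and was carried
into infinite dimensions by Szarek \cite{S}.

We use Johnson's characterization of amenability \cite{J2} as the definition. Here
$\pi$ is the product map, and the module actions are $a(b\otimes c)=ab\otimes c$ and
$(b\otimes c)a=b\otimes ca$.

\begin{definition}
A Banach algebra $\mathcal A$ is $\lambda$-amenable if there is a net $(d_i)$ in
$\mathcal A\pten\mathcal A$ with $\|d_i\|\le\lambda$ such that $ad_i-d_ia\to0$ and
$\pi(d_i)a\to a$ for every $a\in\mathcal A$. It is amenable if it is
$\lambda$-amenable for some $\lambda$.
\end{definition}

By rescaling, it is enough to have $\limsup\|d_i\|\le\lambda$. The net $(\pi(d_i))$ is
a two-sided approximate identity, and all our approximate identities will be two-sided.

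\section{Notation}

Scalars are complex. We write $\B(X,Y)$, $\K(X,Y)$ and $\F(X,Y)$ for the bounded, the
compact and the approximable operators. We shall use the fact that $\F(X)$ has a bounded
approximate identity if and only if $X^*$ has the bounded approximation property
\cite[Theorem 3.3]{GW}. The average over a finite set is written $\Ave$.

Hilbert space norms are written $|x|$. For an operator $T$ between Hilbert spaces, $T^*$
is the adjoint, $\|T\|_\infty$ the operator norm and $\|T\|_{\HS}$ the Hilbert--Schmidt
norm. On a space of dimension $D$ we put $\tau=D^{-1}\tr$, and for operators defined on
it we put $\|T\|_2=\tau(T^*T)^{1/2}$. A unit vector is regarded, when convenient, as an
isometry defined on $\C$. If $G$ is a finite irreducible group of unitary $n\times n$
matrices, the orthogonality relations give, for every matrix $M$,
\begin{equation}\label{schur}
\Ave_{g\in G}gMg^{-1}=\tau(M)I,\qquad
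\Ave_{g\in G}|\tr(gM)|^2=\frac1n\|M\|_{\HS}^2 .
\end{equation}

\begin{definition}\label{defA}
A Banach space $X$ has weak property $(\A)$ if there are nets of operators
$\alpha_i:\C^{n_i}\to X$ and $\beta_i:X\to\C^{n_i}$, and finite irreducible groups
$G_i\subset GL_{n_i}(\C)$, such that $\alpha_i\beta_i\to I_X$ in the weak operator
topology and
\[
\sup_i\max_{g\in G_i}\|\alpha_ig\beta_i\|<\infty,\qquad
\liminf_i|\tau(\beta_i\alpha_i)|>0 .
\]
\end{definition}

Property $(\A)$ of \cite[Definition 4.1]{GJW} requires in addition that
$\beta_i\alpha_i=I$, and that the operators $\alpha_i\beta_i$ and their adjoints converge
strongly. In \cite[Remark 4.2.a]{GJW} the condition $\beta_i\alpha_i=I$ is relaxed to
$\tau(\beta_i\alpha_i)\to1$. Both properties imply weak property $(\A)$.

\section{Complemented subspaces}

A tensor $w$ of operators may have a much larger norm than its product $\pi(w)$. We
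shall see that the difference disappears when $w$ is routed through a suitably normed
power of the underlying space. This is all that is needed to build approximate diagonals.

Let $E$ be a Banach space and $Y=\C^N\otimes E$. For $\xi\in\C^N$ define $J_\xi:E\to Y$
and $R_\xi:Y\to E$ by $J_\xi x=\xi\otimes x$ and
$R_\xi(\eta\otimes x)=\langle\eta,\xi\rangle x$. For any matrix $V$, the sum
$\sum_\xi R_\xi\otimes J_{V\xi}$ over an orthonormal basis does not depend on the basis.
Define
\[
\Theta:\B(E)\otimes\B(E)\to\B(Y,E)\otimes\B(E,Y),\qquad
\Theta(a\otimes b)=\frac1N\sum_\xi aR_\xi\otimes J_\xi b .
\]
Then $\Theta$ is a $\B(E)$-bimodule map and $\pi\Theta=\pi$.

\begin{lemma}\label{dilute}
Let $\mathcal J$ stand for $\K$ or for $\B$. Let $2<q<\infty$, $\varepsilon>0$, and let
$w_1,\dots,w_m$ belong to the algebraic tensor product
$\mathcal J(E)\otimes\mathcal J(E)$. There are $N$ and a norm on $Y=\C^N\otimes E$,
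equivalent to the product norm, such that:
\begin{enumerate}
\item[(i)] $Y$ is isometric to a subspace of a finite $\ell_q$-sum of copies of $E$;
\item[(ii)] $\|\Theta(w_t)\|\le\|\pi(w_t)\|+\varepsilon$ in
$\mathcal J(Y,E)\pten\mathcal J(E,Y)$ for each $t$;
\item[(iii)] if $\mathcal J=\K$ and $\K(E)$ has an approximate identity bounded by
$\lambda$, then so has $\K(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $w_t=\sum_{l=1}^na_{tl}\otimes b_{tl}$, and let $N>mn^2$ be an odd prime. Put
$\omega=e^{2\pi i/N}$. Let $V$ be the diagonal matrix with entries $\omega^{x^2}$,
$x\in\mathbb Z/N$, and let $\varphi_k=N^{-1/2}(\omega^{kx})_x$. The evaluation of
quadratic Gauss sums gives
\[
|\langle V^\nu\varphi_k,V^{\nu'}\varphi_{k'}\rangle|=N^{-1/2}
\qquad(\nu\not\equiv\nu'\bmod N);
\]
these are the mutually unbiased bases of \cite{WF}. Let $\zeta=e^{2\pi i/n}$. For
$\alpha=(t,c,k)$ with $1\le t\le m$, $1\le c\le n$ and $k\in\mathbb Z/N$, put
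\[
\xi_{\alpha l}=\zeta^{cl}\,V^{(t-1)n^2+(c-1)n+l}\varphi_k,\qquad
v_\alpha=\sum_{l=1}^na_{tl}R_{\xi_{\alpha l}},\qquad
u_\alpha=\sum_{l=1}^nJ_{\xi_{\alpha l}}b_{tl}.
\]
For fixed $t,c,l$ the vectors $\xi_{\alpha l}$ form an orthonormal basis, and
$\xi_{\alpha l'}=\zeta^{c(l'-l)}V^{l'-l}\xi_{\alpha l}$. Therefore
\[
\sum_kv_\alpha\otimes u_\alpha
=\sum_{l,l'}\zeta^{c(l'-l)}\sum_\xi a_{tl}R_\xi\otimes J_{V^{l'-l}\xi}\,b_{tl'} .
\]
The inner sum is independent of $c$, so averaging over $c$ removes the terms with
$l\ne l'$. Thus
\begin{equation}\label{ave}
\Theta(w_t)=\Ave_{c,k}\ v_{(t,c,k)}\otimes u_{(t,c,k)} .
\end{equation}

Write $y\in Y$ as $(y(x))_{x\in\mathbb Z/N}$ with $y(x)\in E$, and define
\[
\|y\|^q=\sum_\alpha\|v_\alpha y\|^q+\sum_x\|y(x)\|^q .
\]
Then (i) holds and $\|v_\alpha\|\le1$. Distinct vectors $\xi_{\alpha l}$ have inner
product of modulus at most $N^{-1/2}$, and all their coordinates have modulus
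$N^{-1/2}$. So, with constants independent of $N$,
\[
\|v_\alpha u_\alpha-\pi(w_t)\|=O(N^{-1/2}),\qquad
\|v_\beta u_\alpha\|=O(N^{-1/2})\quad(\beta\ne\alpha),
\]
and each coordinate of $u_\alpha$ has norm $O(N^{-1/2})$. The definition of the norm has
$(mn+1)N$ terms. Hence
\[
\|u_\alpha\|^q\le\bigl(\|\pi(w_t)\|+O(N^{-1/2})\bigr)^q+O(N^{1-q/2}).
\]
Since $q>2$, (ii) follows from \eqref{ave} when $N$ is large. Fix such an $N$.

For (iii), let $(e_i)$ be the approximate identity and put $\tilde e_i=I\otimes e_i$.
This is an approximate identity for $\K(Y)$, which is isomorphic to $M_N(\K(E))$. As the
$a_{tl}$ are compact,
\[
v_\alpha\tilde e_i-e_iv_\alpha=\sum_l(a_{tl}e_i-e_ia_{tl})R_{\xi_{\alpha l}}\to0
\]
in norm. Hence $\limsup\|\tilde e_i\|\le\lambda$, and we rescale.
\end{proof}

Part (iii) allows the lemma to be applied repeatedly with no loss in the constant.

\begin{theorem}\label{main}
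For a Banach space $E$ and $\lambda\ge1$ the following are equivalent.
\begin{enumerate}
\item[(i)] $\K(E)$ has an approximate identity bounded by $\lambda$.
\item[(ii)] $E$ is isometric to a $1$-complemented subspace of a Banach space $X$ such
that $\K(X)$ is $\lambda$-amenable.
\end{enumerate}
Given $2<q<\infty$, the space $X$ may be taken to be a closed subspace of an $\ell_q$-sum
of copies of $E$. It may also be taken to be separable if $E^*$ is separable, and to have
the approximation property if $E$ has it.
\end{theorem}

\begin{proof}
If (ii) holds, then $\K(X)$ has an approximate identity bounded by $\lambda$, and its
compression to $E$ gives (i).

Assume (i). We construct index sets $\Gamma_0\subset\Gamma_1\subset\cdots$ and spaces
$X_\gamma$. Each $X_\gamma$ will be isomorphic to a finite power of $E$ and isometric to
a subspace of a finite $\ell_q$-sum of copies of $E$, and $\K(X_\gamma)$ will have an
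approximate identity bounded by $\lambda$. For a finite set $\Delta$ of indices, the
$\ell_q$-sum $X_\Delta$ of the $X_\gamma$, $\gamma\in\Delta$, then has the same three
properties. Begin with $\Gamma_0=\{0\}$ and $X_0=E$.

Suppose that $\Gamma_n$ is given. For each non-empty finite $\Delta\subset\Gamma_n$ fix a
dense subset $\mathcal D_\Delta$ of $\K(X_\Delta)$. To obtain $\Gamma_{n+1}$, add one new
index $\gamma$ for every triple $(\Delta,F,k)$, where $F\subset\mathcal D_\Delta$ is
finite and $k\in\mathbb N$. The space $X_\gamma$ is defined as follows. Choose
$e\in\K(X_\Delta)$ with
\[
\|e\|\le\lambda,\qquad\|ea-a\|<1/k,\qquad\|ae-a\|<1/k\qquad(a\in F).
\]
By Cohen's factorization theorem, $e=bc$ with $b,c\in\K(X_\Delta)$. Put $w=b\otimes c$.
Let $X_\gamma$ be the space given by Lemma~\ref{dilute} for $X_\Delta$, for
$\varepsilon=1/k$, and for the tensors $w$ and $aw-wa$, $a\in F$. Since
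$\pi(aw-wa)=ae-ea$, the tensor $d_\gamma=\Theta(w)$ satisfies
\begin{equation}\label{dg}
\pi(d_\gamma)=e,\qquad\|d_\gamma\|\le\lambda+1/k,\qquad
\|ad_\gamma-d_\gamma a\|\le3/k\quad(a\in F).
\end{equation}

Let $X$ be the $\ell_q$-sum of all the $X_\gamma$, and let $P_\Delta$ be the coordinate
projection onto $X_\Delta$. Composing with coordinate inclusions and projections, we
regard $\K(X_\Delta)$ as a subalgebra of $\K(X)$ and $d_\gamma$ as an element of
$\K(X)\pten\K(X)$. Then \eqref{dg} remains true. The $P_\Delta$ and their adjoints
converge strongly to the identity, so $P_\Delta aP_\Delta\to a$ in norm for
$a\in\K(X)$. Every finite subset of $\K(X)$ can therefore be approximated by one of the
sets $F$, and \eqref{dg} shows that $\K(X)$ is $\lambda$-amenable.

If $E^*$ is separable, then so is each $\K(X_\Delta)$, and all the sets above may be
taken countable. If $E$ has the approximation property, then so has each $X_\Delta$, and
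hence so has $X$.
\end{proof}

\begin{corollary}
There is a separable reflexive Banach space $X$ which fails the approximation property
and for which $\K(X)$ is $1$-amenable.
\end{corollary}

\begin{proof}
Willis \cite[Propositions 3 and 4]{W} constructed a separable reflexive space $E$ which
fails the approximation property, but on which a net of compact contractions converges
strongly to the identity. By reflexivity the adjoints converge in the weak operator
topology. After passing to convex combinations, both the operators and their adjoints
converge strongly. They then form an approximate identity for $\K(E)$ bounded by $1$.
The space $X$ of Theorem~\ref{main} is separable and reflexive, and it contains a
complemented copy of $E$.
\end{proof}

As foreseen in \cite[Section 7]{GJW}, the quotient $\K(X)/\F(X)$ is then a non-zero
radical amenable Banach algebra. Such algebras were first found, by other methods, by
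Runde \cite{Ru} and Read \cite{Re}.

\begin{corollary}
A Banach space $E$ is isomorphic to a complemented subspace of a space $X$ with $\F(X)$
amenable if and only if $E^*$ has the bounded approximation property.
\end{corollary}

\begin{proof}
If $\F(X)$ is amenable, then $X^*$ has the bounded approximation property, and so has
$E^*$. Conversely, if $E^*$ has that property, then $E$ has the approximation property
and $\K(E)=\F(E)$ has a bounded approximate identity. Theorem~\ref{main} gives a space
$X$ with the approximation property, so that $\F(X)=\K(X)$ is amenable.
\end{proof}

\begin{corollary}
Every Banach algebra is isometrically isomorphic to a closed subalgebra of a
$1$-amenable Banach algebra.
\end{corollary}

\begin{proof}
Embed the algebra isometrically in $\B(E)$, where $E$ is its unitization. Repeat the
construction of Theorem~\ref{main} with $\mathcal J=\B$, $\mathcal D_\Delta=\B(X_\Delta)$
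and $w=I\otimes I$, disregarding approximate identities for the compact operators. By
\eqref{dg}, with $\lambda=1$, the closure of $\bigcup_\Delta P_\Delta\B(X)P_\Delta$ is
$1$-amenable. It contains $\B(E)$.
\end{proof}

No enlargement is needed if $X$ already contains the auxiliary spaces.

\begin{theorem}\label{suff}
Suppose that $\F(X)$ has an approximate identity bounded by $\lambda$. Suppose also that,
for some $q\in(2,\infty)$ and some $C$, the identity of each finite dimensional subspace
of $\ell_q(X)$ factors through $X$ as $RS$ with $\|R\|\|S\|\le C$. Then $\F(X)$ is
$C\lambda$-amenable. In particular, $\F(C_p)$ is $1$-amenable for $1<p<\infty$.
\end{theorem}

\begin{proof}
Let $F$ be a finite set of finite rank operators and let $\varepsilon>0$. Choose a finite
rank operator $e$ with $\|e\|\le\lambda$ and $\|ea-a\|,\|ae-a\|<\varepsilon$ for
$a\in F$. Write $e=bc$ with $b$ and $c$ of finite rank. Apply Lemma~\ref{dilute} to
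$E=X$ and the tensors $w=b\otimes c$ and $aw-wa$, taking all the $a_{tl}$ and $b_{tl}$
of finite rank. The ranges of the $b_{tl}$ span a finite dimensional space $X_0$, and
every $u_\alpha$ takes values in $Y_0=\C^N\otimes X_0$. So \eqref{ave} and
Lemma~\ref{dilute}(ii) hold with $Y_0$ in place of $Y$.

Factor the identity of $Y_0$ as $RS$, and let $d\in\F(X)\pten\F(X)$ be the image of
$\Theta(w)$ under $v\otimes u\mapsto vR\otimes Su$. Then $\pi(d)=e$,
$\|d\|\le C(\lambda+\varepsilon)$ and $\|ad-da\|\le3C\varepsilon$ for $a\in F$. This
proves the first assertion. For $C_p$ we may take $\lambda=1$ and any $C>1$.
\end{proof}

\section{Vectors in general position}

We now prepare the example without property $(\A)$. For the rest of the paper fix
$2<r<q<\infty$. Let $p$ and $r'$ be the exponents conjugate to $q$ and $r$, so that
$p<r'<2$, and put
\[
\theta=1-p/r'\in(0,1),\qquad s=2p/(2-p).
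\]
The lemmas of this section use standard facts about nets and concentration of measure,
for which see \cite{V}. We also use the following: if $x,y\in\C^N$ are unit vectors and
$O$ is a Haar distributed unitary, then
\begin{equation}\label{haar}
\mathbb P\{|\langle Ox,y\rangle|>t\}=(1-t^2)^{N-1}\qquad(0<t<1).
\end{equation}

\begin{lemma}\label{lr}
Given $B$ and $\varepsilon>0$ there is $\mu>0$ with the following property. If $V_k$ are
finitely many isometries into a Hilbert space such that $\sum|V_k^*x|^2\le B|x|^2$ for
all $x$ and $\|V_k^*V_l\|_\infty\le\mu$ for $k\ne l$, then
$\sum|V_k^*x|^r\le(1+\varepsilon)|x|^r$ for all $x$.
\end{lemma}

\begin{proof}
Let $|x|=1$ and $n=\lceil\mu^{-1/2}\rceil$. The Gram matrix of any $n$ of the isometries
has norm at most $1+n\mu$. So the $n$ largest of the numbers $|V_k^*x|^2$ have sum at
most $1+n\mu$, and each of the others is at most $(1+n\mu)/n$. Hence
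\[
\sum|V_k^*x|^r\le(1+n\mu)^{r/2}+B\bigl((1+n\mu)/n\bigr)^{r/2-1},
\]
and the right side tends to $1$ as $\mu\to0$.
\end{proof}

The next lemma is a restricted isometry estimate of a familiar kind.

\begin{lemma}\label{bases}
Given $\kappa\in\mathbb N$ and $\varepsilon\in(0,1)$ there is $\delta>0$ such that, for
all large $N$, there are $\kappa$ orthonormal bases of $\C^N$ with these properties:
\begin{enumerate}
\item[(i)] vectors from different bases have inner product of modulus at most $N^{-1/4}$;
\item[(ii)] $\sum_{\xi\in I}|\langle x,\xi\rangle|^2\le(1+\varepsilon)|x|^2$ for all $x$,
whenever $I$ consists of at most $\delta\kappa N$ of the $\kappa N$ vectors.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the columns of independent Haar unitaries $O_1,\dots,O_\kappa$. By \eqref{haar}, (i)
holds with probability tending to $1$. In each coordinate subspace of dimension
$\lfloor\delta\kappa N\rfloor$ choose a $\frac14$-net of the unit sphere with at most
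$9^{2\delta\kappa N}$ points. Together these nets have at most $e^{c(\delta)N}$ points,
where $c(\delta)\to0$ as $\delta\to0$. If $\delta$ is small, then \eqref{haar} shows that,
with probability tending to $1$,
$|\langle O_ax,O_by\rangle|\le\varepsilon/(2\kappa)$ for all net points $x,y$ and all
$a\ne b$. Each off-diagonal block of the Gram matrix of $I$ then has norm at most
$\varepsilon/\kappa$, which gives (ii).
\end{proof}

Part (iv) of the following lemma will force operators to be nearly scalar.

\begin{lemma}\label{frame}
Given $\varepsilon\in(0,1)$ there is $\kappa'\in\mathbb N$ such that, for all large $D$,
there is a set $Z$ of $\kappa'D$ unit vectors in $\C^D$ with these properties:
\begin{enumerate}
\item[(i)] $|\langle z,z'\rangle|\le D^{-1/4}$ for distinct $z,z'\in Z$;
\item[(ii)] $\|D\Ave_zzz^*-I\|_\infty\le\varepsilon$, and
$\|T\|_2\le2\Ave_z|Tz|$ for every operator $T$ from $\C^D$ to a Hilbert space;
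\item[(iii)] $\sum_z|\langle x,z\rangle|^r\le2|x|^r$ for all $x$;
\item[(iv)] $\Ave_z\sum_{z'}|\langle Az,z'\rangle|^q\le\varepsilon^q\|A\|_\infty^q$
whenever $\tr A=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_S$, $S=\kappa'D$, be independent and uniform on the sphere. We show that
for large $\kappa'$ each property holds with probability tending to $1$ as $D\to\infty$.
The letter $c$ denotes positive absolute constants. Property (i) follows from
\eqref{haar}.

For a unit vector $x$, the variable $\sqrt D\,|\langle x,z_i\rangle|$ is subgaussian with
an absolute constant. It has second moment $1$ and fourth moment at most $2$, and hence
mean at least $2^{-1/2}$. Apply Bernstein's inequality to it and to its square, at each
point of a $\frac1{10}$-net of the sphere. The net may be taken to have at most $21^{2D}$
points, while the probability of failure at one point is $O(e^{-c\varepsilon^2S})$. For
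large $\kappa'$ this gives the first part of (ii), and also
\[
\Ave_z|\langle x,z\rangle|\ge|x|/(2\sqrt D)\qquad(x\in\C^D).
\]
Applying this to the rows of $T$ and using Minkowski's inequality gives the second part.
Property (iii) follows from (i), (ii) and Lemma~\ref{lr} with $B=2\kappa'$.

For (iv), fix $\eta\in(0,1)$ with $2(2\eta)^{q-r}+6\eta\le\varepsilon^q$, and let $A$ be a
contraction of trace zero. Call $i$ \emph{bad} if $|\langle Az_i,z_l\rangle|>\eta$ or
$|\langle Az_l,z_i\rangle|>\eta$ for some $l\le i$. Given $z_1,\dots,z_{i-1}$, each of
these inner products is a $2$-Lipschitz function of $z_i$ with mean zero. By concentration
on the sphere, the conditional probability that $i$ is bad is at most $e^{-c\eta^2D}$ for
large $D$. So the probability that $\eta^{r+1}S$ or more indices are bad is at most
$2^S\exp(-c\eta^{r+3}DS)$. The contractions of trace zero have an $\eta$-net of at most
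$(3/\eta)^{2D^2}$ elements. If $\kappa'$ is large, we may therefore assume that every $A$
in the net has fewer than $\eta^{r+1}S$ bad indices.

Let $A$ be in the net. If $i$ is not bad and $|\langle Az_i,z_l\rangle|>\eta$, then $l>i$
and $l$ is bad. By (iii), a given $l$ occurs in this way for at most $2\eta^{-r}$ values
of $i$. So $\max_l|\langle Az_i,z_l\rangle|\le\eta$ for all but $3\eta S$ values of $i$.
For an arbitrary contraction of trace zero, the same holds with $2\eta$ as the bound on
the maximum. By (iii) again, the average in (iv) is at most $2(2\eta)^{q-r}+6\eta$.
\end{proof}

\section{A subspace of $\ell_2\oplus\ell_q$}

The space is built in stages. Each stage contains many copies of the preceding one, and
these supply a generalized diagonal for the preceding stage. It also contains a heavily
weighted set $Z_j$ from Lemma~\ref{frame}, which destroys the symmetry of the new stage.

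We construct Hilbert spaces $H_j$ of dimension $D_j$, weights $L_j$ and finite sets
$Z_j\subset H_j$, starting from $H_0=\C$ and $L_0=1$. At stage $j\ge1$ we make the
following choices, in the order given.
\begin{enumerate}
\item[(a)] Put $\kappa_j=D_{j-1}^2$, and let $\delta_j$ be given by Lemma~\ref{bases} for
$\kappa_j$ and $2^{-j}$.
\item[(b)] Choose $\gamma_j\in(0,\frac12)$ with
$\gamma_j^\theta\le\delta_j/(jD_{j-1}^2)$.
\item[(c)] Choose $L_j$ so that $\rho_j=L_{j-1}/L_j$ is at most $\gamma_j/j$. In
particular $L_j\ge2L_{j-1}$.
\item[(d)] Put $\varepsilon_j=L_j^{-s-4}$, and let $\kappa_j'$ be given by
Lemma~\ref{frame} for $\varepsilon_j$. Define $t_j$ and $M_j$ by
\[
L_jt_j^\theta=2^{-j},\qquad
M_j=\Bigl(\sum_{1\le i<j}\#Z_i\Bigr)\sum_{1\le i\le j}(2/t_i)^p .
\]
\item[(e)] Choose $\mu_j>0$ so small that
\begin{equation}\label{mu}
M_jL_j\mu_j\le2^{-j},\qquad 4(3L_j)^q\mu_j^{q-r}\le2^{-j},
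\end{equation}
and so that Lemma~\ref{lr} applies with $B=\kappa_j$ and $\varepsilon=2^{-j}$.
\item[(f)] Put $H_j=\C^{N_j}\otimes H_{j-1}$, where $N_j$ is large enough for the next
paragraph and for
\begin{equation}\label{big}
D_j^{1/2}\ge jL_j^{s+1}/\gamma_j .
\end{equation}
\end{enumerate}

Let $\Omega_1,\dots,\Omega_{\kappa_j}$ be unitaries on $H_{j-1}$ which are orthonormal for
$\tau$; the products of powers of the cyclic shift and of the diagonal matrix of roots of
unity will do. Take $\kappa_j$ bases of $\C^{N_j}$ from Lemma~\ref{bases}. Let $\U_j$ be
the family of the $\kappa_jN_j$ isometries
\[
U:H_{j-1}\to H_j,\qquad Ux=\xi\otimes\Omega_ax\qquad
(\xi\text{ in the $a$-th basis}).
\]
Take $Z_j\subset H_j$ from Lemma~\ref{frame} and rotate it by a Haar unitary, which
preserves all the properties in that lemma. Take also an independent random orthonormal
basis $\mathfrak B_j$ of $H_j$. By \eqref{haar}, for large $N_j$ we can arrange that
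\begin{equation}\label{coh}
\|V^*V'\|_\infty\le\mu_j,\qquad|V^*b|\le\mu_j
\end{equation}
for all distinct $V,V'\in\U_j\cup Z_j$ and all $b\in\mathfrak B_j$. Since
$\sum_UUU^*=\kappa_jI$, Lemma~\ref{lr} gives
\begin{equation}\label{Ur}
\sum_{U\in\U_j}|U^*x|^r\le(1+2^{-j})|x|^r .
\end{equation}
Lemma~\ref{bases}(ii) gives
\begin{equation}\label{rip}
\sum_{U\in I}|U^*x|^2\le(1+2^{-j})|x|^2\qquad
(I\subset\U_j,\ \#I\le\delta_j\#\U_j).
\end{equation}

Use one fixed member of $\U_j$ to identify $H_{j-1}$ with a subspace of $H_j$. Let $H$ be
the Hilbert space completion of $\bigcup H_j$, let $I_j:H_j\to H$ be the inclusion, and
put $P_j=I_jI_j^*$. Let $\W(i,j)$ be the family of products $U_j\cdots U_{i+1}$ with
$U_l\in\U_l$, indexed by their factors; $\W(j,j)$ consists of the identity. Under our
identifications $\W(i,j)\subset\W(i,j+1)$. The members of $\W_i=\bigcup_j\W(i,j)$ are
isometries from $H_i$ into $H$, which we call \emph{paths of level} $i$. A path of level
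$i-1$ is uniquely of the form $WU$ with $W\in\W_i$ and $U\in\U_i$, and we call it a
\emph{child} of $W$.

A \emph{spike of level} $i\ge1$ is a unit vector $e=Wz$ with $W\in\W_i$ and $z\in Z_i$,
indexed by the pair $(W,z)$. Its weight is $L(e)=L_i$. It is a \emph{spike of} $H_j$ if
$W\in\W(i,j)$.

Since $\prod_{j\ge1}(1+2^{-j})<3$, it follows from \eqref{Ur} and Lemma~\ref{frame}(iii)
that
\[
\sum_{W\in\W_i}|W^*x|^r\le3|x|^r,\qquad
\sum_{e\text{ of level }i}|\langle x,e\rangle|^r\le6|x|^r .
\]
By duality, for finite sums over the paths or the spikes of one level,
\begin{equation}\label{syn}
\Bigl|\sum_WWx_W\Bigr|\le3\Bigl(\sum_W|x_W|^{r'}\Bigr)^{1/r'},\qquad
\Bigl|\sum_ea_ee\Bigr|\le3\|a\|_{r'}\le3\|a\|_p .
\end{equation}

Let $X_j$ be $H_j$ with the norm
\[
\|f\|_j^q=|f|^q+\nu_j(f)^q,\qquad
\nu_j(f)^q=\sum_{e\text{ a spike of }H_j}L(e)^q|\langle f,e\rangle|^q .
\]
The estimate for spikes gives
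\begin{equation}\label{dist}
|f|\le\|f\|_j\le3\sum_{i=0}^jL_i|f|\le6L_j|f| .
\end{equation}

\begin{lemma}\label{norms}
Let $U\in\U_j$. Then $\|U^*f\|_{j-1}\le\|f\|_j$ for $f\in H_j$, and
\[
\|Uf\|_j^q\le\|f\|_{j-1}^q+2^{-j}|f|^q\qquad(f\in H_{j-1}).
\]
Moreover $\|b\|_j\le2$ for $b\in\mathfrak B_j$.
\end{lemma}

\begin{proof}
The first assertion follows from the recursion
\[
\nu_j(f)^q=\sum_{U'\in\U_j}\nu_{j-1}(U'^*f)^q+L_j^q\sum_{z\in Z_j}|z^*f|^q .
\]
Let $|f|=1$, and consider those terms on the right whose index $V\in\U_j\cup Z_j$
satisfies $|V^*f|\le\mu_j$. By \eqref{dist}, each is at most
$(3L_j)^q\mu_j^{q-r}|V^*f|^r$. By \eqref{Ur}, Lemma~\ref{frame}(iii) and \eqref{mu},
their sum is at most $2^{-j}$. By \eqref{coh}, this covers all the terms if
$f\in\mathfrak B_j$, and all but the term $U'=U$ if $f$ is in the range of $U$.
\end{proof}

So for $f\in\bigcup H_j$ the norms $\|f\|_j$ increase to a finite limit $\|f\|_X$. Let $X$
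be the completion. The map $f\mapsto(f,(L(e)\langle f,e\rangle)_e)$ embeds $X$
isometrically in $H\oplus_q\ell_q$, and so $X$ is reflexive. For $W\in\W_j$,
Lemma~\ref{norms} gives
\begin{equation}\label{W}
\|W:X_j\to X\|\le(1+2^{-j})^{1/q},\qquad\|W^*:X\to X_j\|\le1 .
\end{equation}
In particular $\|P_j\|\to1$, and the $P_j$ define a finite dimensional decomposition of
$X$. By reflexivity their adjoints also converge strongly to the identity.

\begin{proposition}\label{amen}
$\F(X)$ is $1$-amenable.
\end{proposition}

\begin{proof}
The tensor $w=\Ave_a\Omega_a^*\otimes\Omega_a$ does not depend on the choice of the
orthonormal basis $(\Omega_a)$ of $\B(H_{j-1})$. Computing it with matrix units shows that
$aw=wa$ for all $a\in\B(H_{j-1})$. In the notation of Section 2,
$\Ave_{U\in\U_j}U^*\otimes U=\Theta(w)$. Hence
\[
d_j=\Ave_{U\in\U_j}\ I_{j-1}(I_jU)^*\otimes(I_jU)I_{j-1}^*
\]
commutes with $P_{j-1}\F(X)P_{j-1}$, and $\pi(d_j)=P_{j-1}$. By \eqref{W},
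$\limsup\|d_j\|\le1$. Finally, $P_jaP_j\to a$ for every $a\in\F(X)$.
\end{proof}

\section{Operators into the dual space}

It is easier to describe operators on the dual. Let $Y$ and $Y_j$ be the duals of $X$ and
$X_j$ with the conjugate complex structure. The inner product identifies $Y_j$ with $H_j$
as a vector space, and $H$ with a dense subspace of $Y$. We have $\|y\|_Y\le|y|$ for
$y\in H$, and
\[
\|y\|_{Y_j}\le|y|\le6L_j\|y\|_{Y_j}\qquad(y\in H_j).
\]
For $W\in\W_j$, \eqref{W} gives $\|W:Y_j\to Y\|\le1$ and $\|W^*:Y\to Y_j\|\le2$. By the
Hahn--Banach theorem,
\begin{equation}\label{hull}
\|y\|_{Y_j}^p=\min\Bigl\{|h|^p+\sum_e|a_e|^p:\ y=h+\sum_ea_eL(e)e\Bigr\},
\end{equation}
where $h\in H_j$ and $e$ runs over the spikes of $H_j$. From now on, unmarked operator
norms refer to $Y$ and $Y_j$.

For $u:H_j\to Y$ let $\|u\|_H$ be its norm when $H_j$ has the Hilbert norm. Define a
seminorm by
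\[
[u]=\sup\Bigl\{\Ave_{b\in\mathfrak B}\|ub\|_Y:\ \mathfrak B\text{ an orthonormal basis of }H_j\Bigr\}.
\]
Then $[u]\le\|u\|_H\le\|u\|$, and $[u]\le\|u\|_2$ if $u$ takes values in $H$. Computing
the trace in the basis $\mathfrak B_j$ gives
\begin{equation}\label{tr}
|\tau(vu)|\le2\|v\|\,[u]\qquad(v:Y\to Y_j).
\end{equation}
As $U$ runs over the members of $\U_j$ belonging to one basis of $\C^{N_j}$, and $b$ runs
over an orthonormal basis of $H_{j-1}$, the vectors $Ub$ form an orthonormal basis of
$H_j$. Since $\|uU\|_H\le\sum_b\|uUb\|_Y$, we get
\begin{equation}\label{child}
\Ave_{U\in\U_j}\|uU\|_H\le D_{j-1}[u].
\end{equation}

The following proposition says that every operator from $Y_j$ into $Y$ is close to a short
scalar combination of paths. In this section $\lesssim$ means inequality up to a constant
depending only on $q$ and $r$.

\begin{proposition}\label{struct}
Let $j\ge1$, let $u:Y_j\to Y$ have norm at most $1$, and put $\lambda_W=\tau(W^*u)$. There
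is a set $\mathcal P\subset\W_j$ such that
\[
\#\mathcal P\lesssim L_j^s,\qquad
\sum_{W\in\mathcal P}|\lambda_W|^p\lesssim1,\qquad
\Bigl[u-\sum_{W\in\mathcal P}\lambda_WW\Bigr]\lesssim\rho_j .
\]
\end{proposition}

\begin{proof}
Choose $J>j$ with $[u-P_Ju]\le\rho_j$ and replace $u$ by $P_Ju$. This does not change
$\lambda_W$ for $W\in\W(j,J)$, and we shall use only such paths. Thus we may assume that
$u$ maps $Y_j$ into $Y_J$ with norm at most $2$. Throughout, $z$ and $z'$ run over $Z_j$.

\emph{Step 1: reduction to few spikes.} Since $\|L_jz\|_{Y_j}\le1$, \eqref{hull} gives
\[
L_juz=h_z+\sum_ea_{z,e}L(e)e,\qquad|h_z|\le2,\quad\|a_z\|_p\le2,
\]
where $e$ runs over the spikes of $H_J$. By \eqref{syn}, the terms of level less than $j$
have a sum of Hilbert norm $\lesssim L_{j-1}$. For $i\ge j$, the terms of level $i$ with
$|a_{z,e}|\le t_i$ have a sum of Hilbert norm at most $6L_it_i^\theta=6\cdot2^{-i}$. Move
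all these terms into $h_z$. Now $|h_z|\lesssim L_{j-1}$, only spikes of levels $i\ge j$
occur, and for each $z$ at most $(2/t_i)^p$ spikes of level $i$ occur.

Let $\mathcal M$ consist of the spikes of level greater than $j$ which occur for some $z$,
together with the paths $W\in\W_j$ for which some spike $Wz'$ occurs for some $z$. For
these paths put $L(W)=L_j$. For $l>j$, at most $M_l$ members of $\mathcal M$ have level at
most $l$.

\emph{Step 2: near orthogonality.} Let $V,V'\in\mathcal M$ be distinct, and write them as
products of their factors, from the top level downwards. After a common initial part,
which is a path of some level $l>j$, they continue with distinct members of
$\U_l\cup Z_l$. Then both have level at most $l$, and $\|V^*V'\|_\infty\le\mu_l$ by
\eqref{coh}. Hence, by \eqref{mu}, for each $V\in\mathcal M$,
\[
\sum_{V'\ne V}\|V^*V'\|_\infty\max\{L(V),L(V')\}\le\sum_{l>j}M_lL_l\mu_l\le1 .
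\]
On the Hilbert direct sum of the domains of the members of $\mathcal M$, define
$\Phi((x_V))=\sum Vx_V$ and $\Lambda((x_V))=(L(V)x_V)$. The Schur test gives
\[
\|\Phi\|_\infty^2\le2,\qquad\|(\Phi^*\Phi-I)\Lambda\|_\infty\le1 .
\]

Put $c_{z,e}=a_{z,e}$ for spikes $e\in\mathcal M$, and $c_{z,W}=\sum_{z'}a_{z,Wz'}z'$ for
paths $W\in\mathcal M$. Then $L_juz=h_z+\Phi\Lambda c_z$, and $|c_z|\lesssim1$ by
\eqref{syn}. The vector
\[
k_z=L_j^{-1}\bigl(\Phi^*h_z+(\Phi^*\Phi-I)\Lambda c_z\bigr)
\]
satisfies $|k_z|\lesssim\rho_j$, and
\begin{equation}\label{comp}
V^*uz=\frac{L(V)}{L_j}c_{z,V}+k_{z,V},\qquad
(u-\Phi\Phi^*u)z=L_j^{-1}h_z-\Phi k_z .
\end{equation}
By Lemma~\ref{frame}(ii), $\|u-\Phi\Phi^*u\|_2\lesssim\rho_j$. It remains to treat
$\Phi\Phi^*u=\sum_{V\in\mathcal M}VV^*u$.

\emph{Step 3: negligible members.} For members $V$ of $\mathcal M$ define $m_V,n_V\ge0$ by
\[
m_e^p=\Ave_z|a_{z,e}|^p,\qquad m_W^p=\Ave_z\sum_{z'}|a_{z,Wz'}|^p,\qquad
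n_V^2=\Ave_z|k_{z,V}|^2 .
\]
Then $\sum m_V^p\lesssim1$ and $\sum n_V^2\lesssim\rho_j^2$. By \eqref{comp}, \eqref{syn}
and Lemma~\ref{frame}(ii),
\begin{equation}\label{size}
\|V^*u\|_2\lesssim\frac{L(V)}{L_j}m_V+n_V .
\end{equation}

Let $\mathcal M_1$ consist of the members with $n_V\ge L(V)m_V/L_j$ and the paths with
$m_W^{2-p}\le\rho_j^2$. By \eqref{size},
\[
\Bigl\|\sum_{V\in\mathcal M_1}VV^*u\Bigr\|_2^2
\le2\sum_{V\in\mathcal M_1}\|V^*u\|_2^2
\lesssim\sum n_V^2+\rho_j^2\sum m_V^p\lesssim\rho_j^2 .
\]
Let $\mathcal M_2$ consist of the remaining spikes. For these,
$\|e^*u\|_2\lesssim L(e)m_e/L_j$. By \eqref{hull} and Jensen's inequality,
\[
\Bigl[\sum_{e\in\mathcal M_2}ee^*u\Bigr]
\le\Bigl(\sum_{e\in\mathcal M_2}\frac{\|e^*u\|_2^p}{L(e)^p}\Bigr)^{1/p}
\lesssim\frac1{L_j}\le\rho_j .
\]

\emph{Step 4: the scalar part.} Let $\mathcal P$ consist of the remaining paths. They
satisfy $m_W^p>\rho_j^s$, so $\#\mathcal P\lesssim\rho_j^{-s}\le L_j^s$. They also satisfy
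$|\lambda_W|\le\|W^*u\|_2\lesssim m_W$, so $\sum_{\mathcal P}|\lambda_W|^p\lesssim1$.

Fix $W\in\mathcal P$, and put $T=W^*u$ and $A=T-\lambda_WI$. Since $T$ has norm at most
$4$ on $Y_j$, both $\|T\|_\infty$ and $\|A\|_\infty$ are $\lesssim L_j$. Since $\tr A=0$,
Lemma~\ref{frame}(ii) gives
\[
\|A\|_2^2=\tau(A^*T)\le\Bigl|\Ave_z\langle Tz,Az\rangle\Bigr|
+\varepsilon_j\|A^*T\|_\infty .
\]
By \eqref{comp}, $Tz=\sum_{z'}a_{z,Wz'}z'+k_{z,W}$. By H\"older's inequality and
Lemma~\ref{frame}(iv), the sum over $z'$ contributes at most
$m_W\varepsilon_j\|A\|_\infty$ to the average. By the Cauchy--Schwarz inequality and
Lemma~\ref{frame}(ii), $k_{z,W}$ contributes at most $2n_W\|A\|_2$. Therefore
$\|A\|_2^2\lesssim\varepsilon_jL_j^2+n_W^2$. Summing over $\mathcal P$,
\[
\Bigl\|\sum_{W\in\mathcal P}W(W^*u-\lambda_WI)\Bigr\|_2^2
\lesssim\varepsilon_jL_j^{s+2}+\rho_j^2\lesssim\rho_j^2 .
\]
Together with Steps 2 and 3 this proves the proposition.
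\end{proof}

\begin{corollary}\label{two}
For $j\ge1$, $u:Y_j\to Y$ and $v:Y\to Y_j$,
\begin{align}
|\tau(vu)|&\lesssim\|u\|\Bigl(L_j^s\sup_{W\in\W_j}|\tau(vW)|+\rho_j\|v\|\Bigr),
\label{first}\\
[u]&\lesssim\rho_j\|u\|+\|u\|^{1-\theta}\sup_{W\in\W_j}|\tau(W^*u)|^\theta .
\label{second}
\end{align}
\end{corollary}

\begin{proof}
We may assume that $\|u\|=1$. The first inequality follows from
Proposition~\ref{struct} and \eqref{tr}. For the second, \eqref{syn} gives
\[
\Bigl[\sum_{W\in\mathcal P}\lambda_WW\Bigr]\le3\|\lambda\|_{r'}
\le3\|\lambda\|_p^{1-\theta}\|\lambda\|_\infty^\theta .\qedhere
\]
\end{proof}

\section{Failure of property $(\A)$}

Suppose that a bounded irreducible group acts on a complemented finite dimensional
subspace which contains a substantial part of $Y_m$. The group must then move that part
through so many paths of level $m$ that they cannot be nearly orthogonal. This forces the
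subspace to contain a substantial part of some later $Y_j$. A finite dimensional space
cannot do so for ever. We now make this precise.

\begin{theorem}\label{noA}
For every $q\in(2,\infty)$ there is a closed subspace $X$ of $\ell_2\oplus_q\ell_q$, with
a finite dimensional decomposition, such that $\F(X)$ is $1$-amenable and $X$ does not
have weak property $(\A)$. In particular, $X$ does not have property $(\A)$.
\end{theorem}

\begin{proof}
Let $X$ be the space of Section 4. By Proposition~\ref{amen}, only weak property $(\A)$
is in question. Suppose that $X$ has it. Taking adjoints and using reflexivity, we see
that $Y$ has it too. So there are $C\ge1$ and $\sigma_0>0$ such that for every $j_0$ we
can find $\alpha:\C^n\to Y$, $\beta:Y\to\C^n$ and a finite irreducible group $G$ for
which the operators $T_g=\alpha g\beta$ satisfy
\[
\|T_g\|\le C\quad(g\in G),\qquad|\tau(\beta\alpha)|\ge\sigma_0,\qquad
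|\tau(I_{j_0}^*T_1I_{j_0})|\ge\tfrac12 .
\]
After a change of basis in $\C^n$ we may assume that $G$ is unitary. In this proof the
constants in $\lesssim$ may depend on $C$ and $\sigma_0$ as well, but not on $j_0$, $n$,
$\alpha$, $\beta$ or $G$. We shall reach a contradiction when $j_0$ is large.

\emph{Step 1: the last level.} Put
\[
\chi_j=\sup\bigl\{|\tau(vT_gu)|:\ g\in G,\ \|u:Y_j\to Y\|\le1,\
\|v:Y\to Y_j\|\le2\bigr\}.
\]
Then $\chi_{j_0}\ge\frac12>\gamma_{j_0}$. The operator $vT_gu$ has rank at most $n$ and
spectral radius at most $2C$, so $\chi_j\le2Cn/D_j$. By \eqref{big},
$\gamma_jD_j\to\infty$. Hence there is a largest $m\ge j_0$ with $\chi_m\ge\gamma_m$.
Choose $h\in G$, and $u$, $v$ as in the definition of $\chi_m$, with
$|\tau(vT_hu)|\ge\gamma_m/2$.

By \eqref{schur}, $\Ave_gT_gT_{g^{-1}h'}=\tau(\beta\alpha)T_{h'}$ for every $h'\in G$.
Using this twice gives
\[
\Ave_{g,k\in G}T_gT_kT_{k^{-1}g^{-1}h}=\tau(\beta\alpha)^2T_h .
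\]
So there is $k\in G$ for which the operators $T=T_k$, $v_g=vT_gT$ and
$u_g=T_{k^{-1}g^{-1}h}u$ satisfy $\Ave_g|\tau(v_gu_g)|\ge\sigma_0^2\gamma_m/2$. The norms
of $v_g$ and $u_g$ are $\lesssim1$. Thus \eqref{first} gives
\begin{equation}\label{low}
\gamma_m\lesssim L_m^s\Ave_g\sup_{W\in\W_m}|\tau(v_gW)|+\rho_m .
\end{equation}

\emph{Step 2: active paths are nearly orthogonal.} Call a path $W$ of level at least $m$
\emph{active} if $\|TW\|_H\ge D_m^{-1/2}$. A path with an active child is itself active.

Let $j>m$ and $W\in\W_j$. By the choice of $m$, $|\tau(W'^*TW)|<\gamma_j$ for all
$W'\in\W_j$. So \eqref{second} and the choices (b) and (c) of Section 4 give
\[
[TW]\lesssim\rho_j+\gamma_j^\theta\lesssim\frac{\delta_j}{jD_{j-1}^2}.
\]
By \eqref{child} and Markov's inequality, the proportion of the children of $W$ which are
active is at most $D_m^{1/2}D_{j-1}[TW]\lesssim\delta_j/j$. If $j_0$ is large, this
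proportion is at most $\delta_j$ for all $j>m$ and all $W\in\W_j$.

Now apply \eqref{rip} at each level, from a level $J$ down to $m+1$, and let
$J\to\infty$. For the set $\mathcal A$ of active paths of level $m$ we obtain
\begin{equation}\label{bessel}
\sum_{W\in\mathcal A}|W^*x|^2\le\prod_{j>m}(1+2^{-j})\,|x|^2\le3|x|^2\qquad(x\in H).
\end{equation}

\emph{Step 3: averaging over the group.} Put $A=v\alpha:\C^n\to H_m$ and
$B=\beta T|_H:H\to\C^n$. These are bounded operators between Hilbert spaces, and
$v_g|_H=AgB$. We have $\|AgB\|_\infty\le6L_m\|v_g\|\lesssim L_m$. By \eqref{schur},
\[
\Ave_g(AgB)(AgB)^*=\frac1n\|B\|_{\HS}^2AA^*,
\]
and therefore $n^{-1}\|B\|_{\HS}^2\|A\|_\infty^2\lesssim L_m^2$. By \eqref{schur} and
\eqref{bessel},
\[
\sum_{W\in\mathcal A}\Ave_g|\tr(v_gW)|^2
=\frac1n\sum_{W\in\mathcal A}\|BWA\|_{\HS}^2
\le\frac3n\|B\|_{\HS}^2\|A\|_\infty^2\lesssim L_m^2 .
\]
Hence $\Ave_g\sup_{W\in\mathcal A}|\tau(v_gW)|\lesssim L_m/D_m$. If $W\in\W_m$ is not
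active, then \eqref{tr} gives
\[
|\tau(v_gW)|\le2\|vT_g\|\,[TW]\lesssim D_m^{-1/2}.
\]
Substituting these two bounds in \eqref{low}, and using \eqref{big} and (c), we find
\[
\gamma_m\lesssim L_m^{s+1}D_m^{-1/2}+\rho_m\le2\gamma_m/m .
\]
Since $m\ge j_0$, this is impossible when $j_0$ is large.
\end{proof}

\section{Open questions and conclusion}

Theorem~\ref{main} determines the complemented subspaces of the spaces with $\K(X)$
amenable, and Theorem~\ref{noA} shows that property $(\A)$ does not characterize
amenability of $\F(X)$. We have not found an intrinsic description of the spaces $X$
themselves, as was asked for in \cite[Question 7.1]{GJW}. For $\F(X)$ there is the
criterion of \cite{BG}. Any criterion for $\K(X)$ will have to admit spaces without the
approximation property.

The space of Theorem~\ref{noA} has many bounded finite rank projections. What it lacks is
symmetry on their ranges. We do not know whether the projections can also be removed.

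\begin{question}
If $\F(X)$ is amenable, must the identity of $X$ be the strong limit of a bounded net of
finite rank projections?
\end{question}

Our proof depends on the scarcity of operators on the spaces $Y_j$. An unconditional basis
would supply many operators, and so the following case of the converse problem seems to
need a different idea.

\begin{question}
If $X$ has an unconditional basis and $\F(X)$ is amenable, must $X$ have property $(\A)$?
\end{question}

\end{document}
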